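# Transformerless Synthesis of Passive Impedances with $O(n\log n)$ Elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every positive-real function of degree $n$ is shown to be the impedance of a series-parallel network with at most $9(n+2)\log_2(n+2)$ inductors and capacitors and at most $n+1$ resistors. The Bott–Duffin procedure and its refinements need exponentially many elements in the worst case. Converse theorems show that the number of resistors is optimal among networks of bounded size, and that the number of reactive elements is optimal up to the logarithmic factor. The logarithm is removed for impedances of bounded relative bandwidth.

*Keywords:* passivity, network synthesis, chain-scattering, Bott–Duffin procedure

## I. Introduction

A rational function is the impedance of a passive network if and only if it is positive-real. Brune [1] proved this using transformers and $n$ reactive elements, where $n$ is the degree. Bott and Duffin [2] dispensed with transformers, but each cycle of their procedure replaces a function of degree $n$ by two of degree $n-2$. Their networks therefore have on the order of $2^{n/2}$ elements, and the refinements in [3]–[5] improve only the constant. How many elements are really needed is a long-standing question, revived by the use of inerters in mechanical control [6]–[8]. The classical networks are minimal for certain functions of degree two [9], [10], and Hughes [10] notes that the general algorithms have not been improved since the 1950s. We know of no earlier subexponential bound valid for all positive-real functions. The purpose of this paper is to show that the true growth is $n^{1+o(1)}$.

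The upper bound is proved in Section III by an argument that partly resembles the method of Khong and Kao [11]. They factor a quadratic constraint and pass through the associated chain-scattering transformation [12]. This preserves the quadratic form and changes the closed-loop characteristic function by a known factor, so a violated constraint can be turned into an unstable loop. Here the constraint is passivity, the transformations are ladder sections, and we track the *phase* of the characteristic polynomial through them. If a required section could not be extracted, some passive remainder closed on a resistor would have more phase than a stable loop of its order can have.

Several ingredients are classical. Splitting the real part of an impedance is due to Miyata [13], and Kuh [14] split it into low-pass and high-pass groups of terms. These methods cannot by themselves remove a zero of the real part at a finite nonzero frequency. Zero shifting can [16], but only under conditions such as Fujisawa's [15]; Lemma 3 is a condition of that kind. The new point is that a pair of complementary filters of order $O(n)$ always supplies enough phase to remove half of these zeros from each of two branches. The recursion then halves the degree instead of lowering it by two.

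Section IV gives converse theorems. The bound of $n+1$ resistors cannot be lowered by any procedure whose network size is bounded in terms of $n$. Moreover, building on [10], we show that $5\lfloor n/2\rfloor$ reactive elements can be necessary.

Section V proves a linear bound when the zeros of the real part occupy a fixed number of decades. Section VI concludes. We begin with notation and standard facts.

## II. Notation and Preliminaries

Polynomials and rational functions have real coefficients, and $\operatorname{Arg}$ is the principal argument. A polynomial $Q$ is *Hurwitz* if it has no zero in $\operatorname{Re}s\ge0$ and $Q(0)>0$. Its phase $\varphi_Q(\omega)$, $\omega\ge0$, is the continuous argument of $Q(i\omega)$ with $\varphi_Q(0)=0$. If $q=\deg Q\ge1$, the phase increases strictly towards $q\pi/2$. The polynomial $Q^\flat(s):=s^qQ(1/s)$ is also Hurwitz, and

$$\varphi_Q(\omega)+\varphi_{Q^\flat}(1/\omega)=q\pi/2. \tag{1}$$

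The Butterworth polynomial $b_m$ is the Hurwitz polynomial with $|b_m(i\omega)|^2=1+\omega^{2m}$. It satisfies $b_m^\flat=b_m$.

A rational function $Z\not\equiv0$ is *positive-real* (PR) if $\operatorname{Re}Z(s)\ge0$ for $\operatorname{Re}s>0$. We use the following standard facts [16].

- If $Z$ is PR, so are $1/Z$ and $Z^\flat(s):=Z(1/s)$.
- Poles of a PR function on the imaginary axis or at infinity are simple. They contribute terms $cs$, $c/s$ or $cs/(s^2+\omega_0^2)$ with $c>0$. Subtracting all or part of such a term leaves a PR function or zero.
- A proper rational function without poles in $\operatorname{Re}s\ge0$ is determined by its real part on the axis. It is PR or zero if that real part is nonnegative.

An *RLC network* is a finite two-terminal network of resistors, inductors and capacitors with positive values and no magnetic coupling. Inductors and capacitors are called *reactive*. The degree of the impedance never exceeds the number of reactive elements.

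**Definition 1.** $Z$ is *$(\ell,r)$-realizable* if it is the impedance of a series-parallel RLC network with at most $\ell$ reactive elements and at most $r$ resistors. $Z$ *reduces to $Z'$ at cost $c$* if $(\ell,r)$-realizability of $Z'$ implies $(\ell+c,r)$-realizability of $Z$.

Passing to the dual network reduces $Z$ to $1/Z$ at no cost. Exchanging inductors and capacitors reduces $Z$ to $Z^\flat$ at no cost.

Let $Z=N/D$ be PR of degree $n$, with $N$ and $D$ coprime. Factoring the passivity multiplier $\Pi=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$ as in [11] gives, at $s=i\omega$,

$$E_Z(\omega^2):=\frac12\begin{bmatrix}N\\D\end{bmatrix}^*\Pi\begin{bmatrix}N\\D\end{bmatrix}=\operatorname{Re}(N\bar D)=\frac{|N+D|^2-|N-D|^2}{4}.$$

The *loss polynomial* $E_Z(x)$ has degree at most $n$ and is nonnegative on $[0,\infty)$. It is defined up to a positive factor, and identities between loss polynomials are meant in that sense.

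The factor $\chi_Z:=N+D$ is the characteristic polynomial of $Z$ closed on a unit resistor. Since $\operatorname{Re}(1+Z)\ge1$ in the right half-plane, $\chi_Z$ has degree $n$ and no zero in $\operatorname{Re}s\ge0$. We choose the sign of $(N,D)$ to make it Hurwitz and put $\theta_Z:=\varphi_{\chi_Z}$. Thus $\theta_Z$ is nondecreasing and

$$\theta_Z(\omega)\le\frac{\pi}{2}\deg Z. \tag{2}$$

Note that $E_{1/Z}=E_Z$, $\theta_{1/Z}=\theta_Z$ and $E_{Z^\flat}(x)=x^nE_Z(1/x)$.

A PR function is *lossy* if $E_Z\not\equiv0$. In that case let $\nu(Z):=\deg Z-\deg E_Z$. The coefficient of $x^n$ in $E_Z$ is the product of the coefficients of $s^n$ in $N$ and $D$. Hence $\nu(Z)\ge1$ if and only if $Z$ or $1/Z$ has a pole at infinity.

**Definition 2.** A PR function $Z$ is *axial* with *frequencies* $0<\omega_1\le\dots\le\omega_k$ if

$$E_Z(x)=x^a\prod_{j=1}^k(x-\omega_j^2)^2$$

for some integer $a\ge0$. It is *reduced* if, in addition, $a=\nu(Z)=0$.

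A reduced function has degree $2k$, and for $k=0$ it is a resistor. If $Z$ is reduced, so is $Z^\flat$, with the reciprocal frequencies.

## III. Main Results on Transformerless Synthesis

### A. Ladder Sections

We first record how the two elementary sections act on the loss polynomial and the phase.

**Lemma 1.** *Let $Z$ be lossy.*

*(a) Suppose $Z(s)/s\to a>0$ as $s\to\infty$, and let $0<b\le a$. Then $Z$ reduces at cost 1 to $Z':=Z-bs$, and $E_{Z'}=E_Z$. The degree drops by one if $b=a$ and is unchanged otherwise. If $i\omega$ is not a pole of $Z$, then*

$$\theta_{Z'}(\omega)-\operatorname{Arg}(1+Z'(i\omega))=\theta_Z(\omega)-\operatorname{Arg}(1+Z(i\omega)). \tag{3}$$

*(b) Suppose $Z=cs/(s^2+\omega_0^2)+Z'$, where $c,\omega_0>0$ and $Z'$ has no pole at $i\omega_0$. Then $Z$ reduces to $Z'$ at cost 2, and*

$$E_Z=(x-\omega_0^2)^2E_{Z'},\qquad \nu(Z')=\nu(Z),\qquad \theta_{Z'}\ge\theta_Z-\pi.$$

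*Proof.* In both cases $Z'=N'/D'$ is PR. Coprime representations are related by a chain-scattering matrix:

$$\begin{bmatrix}N\\D\end{bmatrix}=\Theta\begin{bmatrix}N'\\D'\end{bmatrix},\qquad 
\Theta=\begin{bmatrix}1&bs\\0&1\end{bmatrix}\quad\text{or}\quad\Theta=\begin{bmatrix}s^2+\omega_0^2&cs\\0&s^2+\omega_0^2\end{bmatrix}.$$

On the axis, $\Theta^*\Pi\Theta$ equals $\Pi$ or $(\omega^2-\omega_0^2)^2\Pi$, respectively. This gives the statements about loss polynomials. The degrees can be read off from $\Theta$. The costs are those of a series inductor and of a series-connected LC tank.

In case (a), $\chi_{Z'}/\chi_Z=(1+Z')/(1+Z)$. This ratio equals 1 at $s=0$ and at poles of $Z$ on the axis. Elsewhere on the axis it is a quotient of two numbers with positive real parts. It therefore avoids $(-\infty,0]$, so its continuous argument is the principal one. This proves (3).

In case (b),

$$\chi_Z/\chi_{Z'}=s^2+\omega_0^2+\frac{cs}{1+Z'}.$$

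For $s=i\omega$ with $\omega\ge0$, this ratio is nonzero and has nonnegative imaginary part. It is positive at $\omega=0$. Its continuous argument therefore stays in $[0,\pi]$. ∎

The next lemma is the converse step. It shows that a zero of the loss polynomial can resist extraction only if the phase there is small.

**Lemma 2.** *Let $Z$ be lossy, let $e=\deg E_Z$, and let $E_Z(\omega_0^2)=0$ with $\omega_0>0$. If*

$$\theta_Z(\omega_0)\ge(e+1)\pi/2,$$

*then $Z$ reduces at cost $\nu(Z)-\nu(Z')+3$ to a lossy $Z'$ with*

$$E_{Z'}=E_Z/(x-\omega_0^2)^2,\qquad \theta_{Z'}(\omega_0)\ge\theta_Z(\omega_0)-3\pi/2.$$

*Proof.* If $Z$ or $1/Z$ has a pole at $i\omega_0$, apply Lemma 1(b). Otherwise $Z(i\omega_0)$ is purely imaginary and nonzero. For any PR function $W$ with $W(i\omega_0)=iX$, $X\in\mathbb R\setminus\{0\}$, define

$$I(W):=\theta_W(\omega_0)-\arctan X+\frac\pi4\operatorname{sgn}X.$$

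This quantity has three properties.

1. $|I(W)-\theta_W(\omega_0)|<\pi/4$.
2. $I(1/W)=I(W)$, because $\arctan X+\arctan(1/X)=\frac\pi2\operatorname{sgn}X$.
3. By (3), a removal as in Lemma 1(a) leaves $I$ unchanged if it preserves the sign of $X$.

Call such a $W$ *admissible* if $E_W=E_Z$ and $I(W)=I(Z)$. We start from $W=Z$. By property 1, every admissible $W$ satisfies

$$\theta_W(\omega_0)>\theta_Z(\omega_0)-\pi/2\ge e\pi/2.$$

The stability bound (2) then forces $\deg W>e$, that is, $\nu(W)\ge1$. By property 2 we may replace $W$ by $1/W$ if necessary, so that $W(s)/s\to a>0$.

If $X\notin(0,a\omega_0]$, then $X-a\omega_0$ has the same sign as $X$. By property 3, $W-as$ is admissible, and its degree is one less. Replace $W$ by this function and repeat. The degree cannot fall indefinitely, so after some number $j\ge0$ of removals we reach an admissible $W$ with $0<X\le a\omega_0$.

Now apply Lemma 1(a) with $b=X/\omega_0$. The function $U:=W-bs$ vanishes at $i\omega_0$, and (3) gives

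$$\theta_U(\omega_0)=I(W)-\pi/4>\theta_Z(\omega_0)-\pi/2.$$

Lemma 1(b), applied to $1/U$, produces $Z'$ with a further phase loss of at most $\pi$. The total cost is $j+3$, and $j\le\nu(Z)-\nu(Z')$. ∎

**Lemma 3.** *Let $Z$ be lossy and $e=\deg E_Z$. Suppose $P=\prod_{j=1}^t(x-\omega_j^2)^2$ divides $E_Z$, where $0<\omega_1\le\dots\le\omega_t$. If $t=0$, or if*

$$\theta_Z(\omega_1)\ge(e+t)\pi/2,$$

*then $Z$ reduces at cost $\nu(Z)+3t$ to a lossy $Z'$ with $E_{Z'}=E_Z/P$ and $\nu(Z')=0$.*

*Proof.* For $t=0$, remove a pole at infinity from the current function or its reciprocal $\nu(Z)$ times. For $t\ge1$, apply Lemma 2 at $\omega_1$ to obtain $Z_1$. If $t\ge2$, monotonicity of the phase gives

$$\theta_{Z_1}(\omega_2)\ge\theta_{Z_1}(\omega_1)\ge\big((e-2)+(t-1)\big)\pi/2.$$

Induction on $t$ therefore applies to $Z_1$, and the costs add up to $\nu(Z)+3t$. ∎

### B. Splitting by Complementary Filters

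We create the phase required by Lemma 3 by splitting the real part. The next lemma is the classical reconstruction of an impedance from its real part [16], together with a phase estimate.

**Lemma 4.** *Let $Q$ be Hurwitz of degree $q$. Let $H\not\equiv0$ be a polynomial of degree at most $q$ that is nonnegative on $[0,\infty)$ and has all its zeros there. Then there is a unique proper function $Z=M/Q$, with $M$ a polynomial, such that*

$$\operatorname{Re}Z(i\omega)=H(\omega^2)/|Q(i\omega)|^2.$$

*It is PR of degree $q$, with $E_Z=H$ and $\theta_Z>\varphi_Q-\pi/2$.*

*Proof.* The required identity is

$$M(s)Q(-s)+M(-s)Q(s)=2H(-s^2).$$

It defines a linear map $M\mapsto H$ between spaces of dimension $q+1$. The map is injective because $M/Q$ is determined by its real part. Hence $M$ exists and is unique, and $Z$ is PR.

A common zero $s_0$ of $M$ and $Q$ would satisfy $H(-s_0^2)=0$. It would then lie on the imaginary axis, which is impossible since $Q$ is Hurwitz. So $\deg Z=q$ and $E_Z=H$. Finally, $\chi_Z=Q(1+Z)$ and $\operatorname{Re}(1+Z)\ge1$. ∎

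**Lemma 5.** *Let $Z=N/D$ be reduced, with frequencies $\omega_1\le\dots\le\omega_k$ and no poles on the imaginary axis. Put $Q(s)=D(s)\,b_m(s/\gamma)$, where $m\ge1$ and $\gamma>0$. Suppose $1\le p\le p'\le k$ and*

$$\varphi_Q(\omega_p)\ge(3k-p+2)\frac\pi2,\qquad \varphi_Q(\omega_{p'})\le(m-p'-1)\frac\pi2. \tag{4}$$

*Then $Z=Z_L+Z_H$, where*

- *$Z_L$ reduces at cost $m+3(k-p+1)$ to a reduced function with frequencies $\omega_1,\dots,\omega_{p-1}$;*
- *$Z_H$ reduces at cost $m+3p'$ to a reduced function with frequencies $\omega_{p'+1},\dots,\omega_k$.*

*Proof.* Here $D$ is Hurwitz of degree $2k$, so $Q$ is Hurwitz of degree $q=2k+m$. Let $E(\omega^2)=\operatorname{Re}(N\bar D)$. Let $Z_L$ and $Z_H$ be given by Lemma 4 with $H=E$ and $H=(x/\gamma^2)^mE$, respectively. Their real parts add up to $E/|D|^2$, so $Z=Z_L+Z_H$.

We have $\nu(Z_L)=m$. Lemma 4 and the first inequality in (4) give

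$$\theta_{Z_L}(\omega_p)>\big(2k+(k-p+1)\big)\pi/2.$$

Lemma 3 thus removes the frequencies $\omega_p,\dots,\omega_k$ at the stated cost.

The function $Z_H^\flat$ has denominator $Q^\flat$ and loss polynomial $\prod_j(x-\omega_j^{-2})^2$, so $\nu(Z_H^\flat)=m$. Lemma 4, identity (1) and the second inequality in (4) give

$$\theta_{Z_H^\flat}(1/\omega_{p'})>q\pi/2-\varphi_Q(\omega_{p'})-\pi/2\ge(2k+p')\pi/2.$$

Lemma 3 removes the frequencies $1/\omega_{p'}\le\dots\le1/\omega_1$. Applying $\flat$ to the remainder completes the proof. ∎

**Proposition 1.** *A reduced function with $k$ frequencies is $(9K\lceil\log_2K\rceil,\,K)$-realizable, where $K=k+1$.*

*Proof.* We use induction on $k$; the case $k=0$ is a resistor. A reduced function has no pole at $0$ or $\infty$. If it has another pole on the axis, Lemma 1(b) reduces it at cost 2 to a reduced function with $k-1$ frequencies, and the claim follows.

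Otherwise take $m=3k+3$ and $p=p'=\lfloor K/2\rfloor$. Both conditions in (4) hold if

$$\varphi_{b_m}(\omega_p/\gamma)=(3k-p+2)\pi/2-\varphi_D(\omega_p).$$

Since $0<\varphi_D(\omega_p)<k\pi$, the right-hand side lies in $(0,m\pi/2)$. The left-hand side takes every value in that interval as $\gamma$ varies, so a suitable $\gamma$ exists.

The two reductions in Lemma 5 cost $2m+3(k+1)=9K$ in total. They leave reduced functions with $K_1-1$ and $K_2-1$ frequencies, where $K_1=\lfloor K/2\rfloor$ and $K_2=\lceil K/2\rceil$. We have $K_1+K_2=K$ and $\lceil\log_2K_j\rceil\le\lceil\log_2K\rceil-1$. Connecting the two networks in series completes the induction. ∎

### C. Arbitrary Positive-Real Functions

**Theorem 1.** *Every PR function of degree $n$ is the impedance of a series-parallel RLC network with at most $9(n+2)\log_2(n+2)$ reactive elements and at most $n+1$ resistors.*

*Proof.* First subtract the terms belonging to poles on the imaginary axis and at infinity. If they have total degree $n_0$, they are realized in series by $n_0$ reactive elements. If nothing remains, we are done. Otherwise the remainder is a proper lossy function $N/D$ with $D$ Hurwitz of degree $n_1=n-n_0$.

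We next decompose its loss polynomial $E$ in the manner of Karlin and Shapley [17]. Since $E\ge0$ on $[0,\infty)$, we may write $E=H_0G$, where

$$H_0=x^a\prod_{j=1}^{k_0}(x-\omega_j^2)^2,\qquad G>0\ \text{ on }[0,\infty).$$

Let $g=\deg G$. There is a Hurwitz polynomial $h$ of degree $g$ with $G(\omega^2)=|h(i\omega)|^2$. Writing $h(i\omega)=A_1(\omega^2)+i\omega A_2(\omega^2)$ gives

$$E=H_0A_1^2+xH_0A_2^2. \tag{5}$$

If $g=0$, the second term is absent. If $g\ge1$, the phase $\varphi_h$ passes through $l\pi/2$ for $l=1,\dots,g-1$. Odd $l$ give $\lfloor g/2\rfloor$ positive zeros of $A_1$, and even $l$ give $\lfloor(g-1)/2\rfloor$ positive zeros of $A_2$. These numbers are the degrees of $A_1$ and $A_2$, so there are no other zeros.

By Lemma 4 and (5), $N/D$ is therefore a sum of at most two axial functions of degree $n_1$. Their numbers of frequencies $k_j$ satisfy $k_j\le n_1/2$. They also satisfy $\sum_j(k_j+1)\le n+1$: for $g=0$ the sum is $k_0+1$, and for $g\ge1$ it is $2k_0+g+1$.

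An axial function of degree $n_1$ with $k$ frequencies reduces at cost $n_1-2k$ to a reduced function with the same frequencies. To see this, apply Lemma 3 with $t=0$ and then $\flat$, and do both once more.

Now apply Proposition 1. The number of resistors is at most $n+1$. Put $\lambda=\log_2(n+2)$, so that $\lambda\ge1$ and $\lceil\log_2(k_j+1)\rceil\le\lambda$. Each axial function needs at most

$$n_1-2k_j+9\lambda(k_j+1)\le\tfrac92\lambda(n_1+2)$$

reactive elements. The total is at most $n_0+9\lambda(n_1+2)\le9\lambda(n+2)$. ∎

**Remark 1.** For even $n$, the procedures of [3]–[5] use up to $5(2^{n/2}-1)$ reactive elements. The bound in Theorem 1 is smaller from $n=14$ onwards. At $n=40$ it is about two thousand, against more than five million. By the analogy in [6], the theorem also holds for mechanical networks of springs, dampers and inerters.

## IV. Converse Theorems

In this section networks may have arbitrary topology. For real $s>0$ every element acts as a positive resistance, so the usual properties of resistive networks apply.

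### A. Resistors

**Theorem 2.** *For all integers $n,\ell\ge1$ there is a PR function of degree $n$ whose RLC realizations with at most $\ell$ reactive elements all contain at least $n+1$ resistors.*

*Proof.* Put $M=\ell+n$ and $\rho=4M^2$, and let

$$Z(s)=1+\sum_{j=1}^n\frac{\rho^j}{1+\kappa^js},\qquad R_j=1+\rho+\dots+\rho^j.$$

For sufficiently large $\kappa$ and each $j=0,\dots,n$, we have $R_j/2\le Z(s)\le2R_j$ on the interval $S_j=[\kappa^{-j-2/3},\kappa^{-j-1/3}]$. We also require $\frac13\log\kappa>M\log\rho$.

Suppose $Z$ has a realization with at most $\ell$ reactive elements and at most $n$ resistors. For $s>0$, let $\beta(s)$ be the least number such that the terminals are joined by a path of elements with impedances at most $\beta(s)$. Keeping only this path shows that $Z(s)\le M\beta(s)$. Shorting all elements of smaller impedance leaves the terminals distinct, which shows that $Z(s)\ge\beta(s)/M$.

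Consequently, for each $s\in S_j$, some element has impedance in

$$T_j=[R_j/(2M),\,2MR_j].$$

A reactive element has impedance in $T_j$ only on an interval of $\log s$ of length $\log\rho$. By the choice of $\kappa$, the reactive elements cannot cover $S_j$. Thus each $T_j$ contains the value of a resistor. The $n+1$ intervals $T_j$ are disjoint because $R_{j+1}>\rho R_j$, a contradiction. ∎

### B. Reactive Elements

Let $r(Z)$ be the least number of reactive elements in an RLC realization of $Z$. Let $\Lambda(n)$ be the maximum of $r(Z)$ over PR functions of degree at most $n$.

We use the following result of Hughes [10]. There is a PR function $Z_0$ of degree two with $r(Z_0)\ge5$ that has no poles or zeros on the imaginary axis or at infinity, and whose real part vanishes at a positive frequency.

**Theorem 3.** *For every $n$,*

$$5\lfloor n/2\rfloor\le\Lambda(n)\le9(n+2)\log_2(n+2).$$

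*Proof.* The upper bound is Theorem 1. For the lower bound, let $Z$ be PR with $Z(\infty)=1$. We construct a PR function of degree at most $\deg Z+2$, finite and nonzero at infinity, that needs at least $r(Z)+5$ reactive elements. Rescaling and iterating from $Z=1$ then proves the claim.

Write

$$Z_0=\frac{u_2s^2+u_1s+u_0}{v_2s^2+v_1s+v_0}$$

with positive coefficients. Its loss polynomial has a double positive zero and so equals $(\sqrt{u_0v_0}-\sqrt{u_2v_2}\,x)^2$. Consider the Darlington section [18]

$$\Phi(s,W)=\frac{(u_2s^2+u_0)W+u_1s}{v_1sW+v_2s^2+v_0}.$$

With $f_j=(\sqrt{u_j},\sqrt{v_j})^T$, it is the Schur complement of the lower right entry in

$$v_1^{-1}\big(sf_2f_2^T+s^{-1}f_0f_0^T\big)+\operatorname{diag}(0,W).$$

This matrix has positive semidefinite Hermitian part when $\operatorname{Re}s>0$ and $\operatorname{Re}W\ge0$. Hence $Z_\lambda(s):=\Phi(s/\lambda,Z(s))$ is PR for every $\lambda>0$. Its degree is at most $\deg Z+2$, and $Z_\lambda(\infty)=u_2/v_2$. For fixed $s>0$, as $\lambda\to\infty$,

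$$Z_\lambda(s)\to(u_0/v_0)Z(s),\qquad Z_\lambda(\lambda s)\to Z_0(s). \tag{6}$$

Suppose $r(Z_\lambda)\le r(Z)+4$ along a sequence $\lambda\to\infty$. Eliminate internal nodes that meet only resistors by star–mesh transformations, and merge parallel resistors. The realizations then have bounded size. Along a subsequence, the graph and element types are fixed, and each element's impedances at $s=1$ and at $s=\lambda$ converge in $[0,\infty]$.

Effective resistance is continuous in the element values on $[0,\infty]$, with $0$ read as a short circuit and $\infty$ as an open circuit. Indeed, Thomson's principle gives upper semicontinuity and Dirichlet's principle gives lower semicontinuity. The two limiting networks therefore realize the two limits in (6).

The impedances of a reactive element at $1$ and at $\lambda$ differ by a factor $\lambda$. Such an element thus has a finite nonzero value in at most one limiting network. This gives $r(Z)+r(Z_0)\le r(Z)+4$, a contradiction. ∎

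## V. Impedances of Bounded Bandwidth

The logarithm in Theorem 1 is the depth of the recursion. A longer filter removes a whole band of frequencies from both branches at once, which gives the following refinement.

**Theorem 4.** *There is an absolute constant $C$ with the following property. Let $Z$ be lossy of degree $n$, and suppose all nonzero zeros of $E_Z$ satisfy $w^2\le|x|\le B^2w^2$, where $w>0$ and $B\ge1$. Then $Z$ is $\big(Cn\log_2(2+\log_2B),\,n+1\big)$-realizable.*

*Proof.* Follow the proof of Theorem 1 until at most two reduced functions remain. This costs at most $2n$ reactive elements. The initial removal of poles only deletes zeros of the loss polynomial, so the zeros of $h$ have moduli in $[w,Bw]$. For $t>1$ it follows that

$$\varphi_h(w/t)\le g\arcsin(1/t)\le g\pi/(2t).$$

Hence each reduced function has at most $n/t$ frequencies below $w/t$. By (1), it also has at most $n/t$ frequencies above $tBw$.

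The zeros $s_l$ of $b_m$ lie on the unit circle and satisfy $\sum_l|\operatorname{Re}s_l|=1/\sin(\pi/(2m))\ge2m/\pi$. Therefore

$$\varphi_{b_m}'(\omega)=\sum_l\frac{|\operatorname{Re}s_l|}{|i\omega-s_l|^2}\ge\frac{2m}{\pi(1+\omega)^2},\qquad\text{so}\qquad\varphi_{b_m}(1/2)\ge\frac{2m}{3\pi}.$$

For $m=8(3k+1)$ this gives $\varphi_{b_m}(1/2)\ge(3k+1)\pi/2$. By (1), $\varphi_{b_m}(2)\le(m-3k-1)\pi/2$.

Define a *cut* of a reduced function as follows. First remove its poles on the axis by Lemma 1(b). If $k\ge1$ frequencies remain, choose one of them, $\gamma$, and let $\omega_p,\dots,\omega_{p'}$ be those in $[\gamma/2,2\gamma]$. The two estimates above and $0<\varphi_D<k\pi$ imply (4) with $m=8(3k+1)$. Lemma 5 then leaves one reduced function with the frequencies below $\gamma/2$ and one with those above $2\gamma$.

Since $2m+6k\le70k$, a cut costs at most 70 elements per frequency present before it. At least one frequency disappears from both branches. By induction, repeated cuts of a function with $k$ frequencies end in at most $k+1$ resistors.

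It remains to choose the cuts. Cut at the largest frequency below $w$, and then at the smallest frequency above $Bw$, whenever these exist. This costs $O(n)$ and leaves functions of three kinds.

- *All frequencies are below $w$.* Cut repeatedly at the largest one. After $j$ cuts the remaining frequencies are below $w/2^j$, so there are at most $n/2^j$ of them. The total cost is at most $140n$.
- *All frequencies are above $Bw$.* This case is symmetric.
- *All frequencies lie in $[w,Bw]$.* Partition this band into at most $1+\log_2B$ octaves and cut at a frequency in the median occupied octave. Each branch retains at most half of the occupied octaves. There are at most $1+\log_2(1+\log_2B)$ rounds, each of total cost $O(n)$.

Adding these costs proves the theorem. ∎

For fixed $B$ the order in Theorem 4 is optimal, since at least $n$ reactive elements are always necessary.

## VI. Conclusions

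This paper showed that avoiding transformers increases the number of reactive elements by at most a logarithmic factor. The worst-case number is $n^{1+o(1)}$, and series-parallel networks achieve this growth with $n+1$ resistors, which is optimal among networks of bounded size. The construction splits the real part by complementary filters. It then uses closed-loop stability, tracked through chain-scattering transformations, to guarantee that the required ladder sections exist.

Whether $\Lambda(n)=O(n)$ in general is not decided here. By Theorem 4, a superlinear lower bound would require impedances whose loss polynomials have zeros spread over an unbounded number of decades. It would also be useful to reduce the constants, so that the construction improves on the classical ones at low degrees.
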